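\documentclass[letterpaper,12pt]{article}
\usepackage{palatino}
\usepackage[margin=.9in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}

\title{Knuth classes, sorting networks and convergence to the Airy sheet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that invariance under Knuth moves produces the Airy sheet, with no assumption of independence. Take a uniformly random element of any Knuth or Coxeter--Knuth class of balanced shape. The longest increasing subsequences of its factors of small macroscopic length converge to the Airy sheet, and the shapes of these factors converge to the extended Airy sheet. For uniformly random sorting networks this holds at every macroscopic length, with explicit constants. The proof extends the convergence method of Vir\'ag and Wu to any number of disjoint paths.
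\end{abstract}

\section{Introduction}

The Airy sheet describes the joint fluctuations of passage times in the KPZ universality class. It was constructed from Brownian last passage percolation in \cite{DOV}. It has since been obtained from uniform permutations and other solvable last passage models \cite{DV}, from colored ASEP \cite{ACH}, and from solvable polymers, see \cite{VW}. All of these models are driven by independent noise. Vir\'ag and Wu \cite{VW} found a way to recognize the limit that does not refer to the noise. Passage times from a distant source form an \emph{action} in the Airy line ensemble, and the growth of the action at infinity locates the source.

This paper shows that independent noise can be replaced by a single symmetry. The main example is the \textbf{random sorting network} of Angel, Holroyd, Romik and Vir\'ag \cite{AHRV}, a uniformly chosen shortest route from the identity to the reverse permutation by adjacent swaps. Its swaps are tied together by a global constraint: each pair of particles swaps exactly once.

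A word $w=w_1\cdots w_n$ of positive integers is \textbf{reduced} if the product of the transpositions $(w_i,w_i+1)$ has $n$ inversions. The \textbf{class} of $w$ consists of the words reachable from it by the following moves on three consecutive letters:
\begin{equation}\label{e:moves}
bac\leftrightarrow bca,\qquad acb\leftrightarrow cab\quad(a<b<c),\qquad a\,(a+1)\,a\leftrightarrow(a+1)\,a\,(a+1).
\end{equation}
A permutation in one-line notation is a reduced word, since its letters are distinct. Its class is the usual Knuth class. Edelman--Greene insertion \cite{EG}, which is Robinson--Schensted insertion in the case of permutations, attaches to each class a partition $\lambda$ of $n$, its \textbf{shape}.

For $0\le a\le b\le1$, let $I^k(a,b)$ be the number of boxes in the first $k$ rows of the shape of the factor $(w_i:an<i\le bn)$. Then $I^1(a,b)$ is the length of the longest strictly increasing subsequence of the factor. For permutations, $I^k(a,b)$ is the largest size of a union of $k$ increasing subsequences.

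The scaling depends only on $\lambda$. Let $\mu$ be the law of the content (column minus row) of the box containing $n$ in a uniform standard tableau of shape $\lambda$, and put
\[
g(u)=u-n\int\frac{\mu(dx)}{u-x}.
\]
For $t\in(0,1)$, let $z$ be the unique solution of $g'(z)=1/(1-t)$ to the right of the support of $\mu$. Write $\lambda_1'$ for the number of rows. We call $(\lambda,t)$ \textbf{$\eps$-regular} if
\begin{equation}\label{e:regular}
\lambda_1\vee\lambda_1'\le\sqrt n/\eps,\qquad z\ge\lambda_1+\eps\sqrt n .
\end{equation}
In that case we set
\begin{equation}\label{e:const}
\beta=z-(1-t)g(z),\qquad \sigma=(1-t)\Big(\frac{g(z)^2|g''(z)|}{2}\Big)^{1/3},\qquad \rho=\frac{2\sigma^2}{g(z)}.
\end{equation}

Let $\cS^k(x,y)$ be the value of the extended Airy sheet \cite{DZ} for $k$ disjoint paths that all start at $x$ and end at $y$. Thus $\cS^1=\cS$ is the Airy sheet. Convergence in law of processes always refers to uniform convergence on compact sets.

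\begin{theorem}\label{t:main}
Fix $\eps,t_0,t>0$ with $t_0+t<1$. Take any sequence of classes, of word lengths $n\to\infty$, for which $(\lambda,t)$ is $\eps$-regular. Let $w$ be uniform in its class. Then, jointly in $k\ge1$ and as functions of $(x,y)\in\R^2$,
\begin{equation}\label{e:main}
\frac{I^k(t_0+\rho x,\;t_0+t+\rho y)-k\beta}{\sigma}-2k\sigma(y-x)\ \longrightarrow\ \cS^k(x,y)\qquad\text{in law.}
\end{equation}
\end{theorem}

The second condition in \eqref{e:regular} cannot be dropped, see Subsection~\ref{s:ES}. It is automatic for short factors, which gives a statement whose hypotheses involve no tableaux.

\begin{corollary}\label{c:short}
Let $w$ be a random permutation or reduced word of length $n$ whose law gives equal probability to words that differ by a move \eqref{e:moves}. Suppose that, with probability tending to one, $w$ has no strictly monotone subsequence longer than $C\sqrt n$. Then \eqref{e:main} holds for all $t<1/(1+4C^2)$, with $\beta,\sigma,\rho$ computed from the shape of $w$.
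\end{corollary}

\begin{corollary}\label{c:sort}
Let $w$ be a uniformly random sorting network on $M$ particles. Then \eqref{e:main} holds as $M\to\infty$ for all $t_0,t>0$ with $t_0+t<1$, where
\[
\beta=M\sqrt{t(2-t)},\qquad \sigma=\Big(\frac{(1-t)^2\beta}{2}\Big)^{1/3},\qquad \rho=\frac{2\sigma^2\sqrt{t(2-t)}}{(1-t)M}.
\]
In particular, $(I^1(t_0,t_0+t)-\beta)/\sigma$ converges to the GUE Tracy--Widom law.
\end{corollary}

The proof rests on Theorem~\ref{t:crit}, which passes from the Airy line ensemble to the extended Airy sheet. It uses the idea from \cite{VW} that growth at infinity locates the source, and applies it to each path of a disjoint family. The resulting limits cover:
\begin{itemize}
\item random sorting networks;
\item uniform reduced words of any permutation with a positive density of inversions;
\item uniform permutations conditioned to have any prescribed balanced shape;
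\item extremal Erd\H os--Szekeres permutations.
\end{itemize}

The closest earlier results concern initial factors, which correspond to rows of a random tableau. Laws of large numbers are due to \cite{AHRV} for staircases and to Pittel and Romik \cite{PR} for squares. Marchal \cite{Mar} found Tracy--Widom fluctuations for square tableaux. Gorin and Rahman \cite{GR} showed that Poissonized tableaux are determinantal, and \cite{BBFM} studied their bulk. Our edge analysis is of the same kind as that of Petrov \cite{Pet} and Duse and Metcalfe \cite{DM} for Gelfand--Tsetlin patterns. We include it in full because we need it uniformly over shapes. A different route to the extended Airy sheet, starting from Brownian last passage, is given by Dauvergne and Syed \cite{DS}.

We do not prove convergence to the directed landscape. That would require restricting the values of the letters as well as their positions, and the resulting pieces are not independent in these models.

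Section~\ref{s:basics} expresses $I^k$ as last passage across the rows of a tableau. Section~\ref{s:rows} proves that the rows converge to the Airy line ensemble. Section~\ref{s:actions} contains the convergence criterion and the proof of Theorem~\ref{t:main}. The corollaries and examples are in Section~\ref{s:appl}, and the appendix constructs the integration contours.

\section{Basics of words and tableaux}\label{s:basics}

The main results of this section are Lemma~\ref{l:iso}, which represents $I^k$ by last passage values, and Lemma~\ref{l:sym}, which supplies the symmetries that usually come from independence.

\subsection{Last passage with several paths}

An \textbf{environment} consists of cadlag functions $A(\cdot,j)$, called lines, on a common interval. For $a\le b$ and $k\le m$, a \textbf{$k$-array} from $a$ to $b$ across $m$ lines is a family $c=(c^i_j:1\le i\le k,\ 1\le j\le m+1)$ with
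\[
c^i_{m+1}=a,\qquad c^i_1=b,\qquad c^i_{j+1}\le c^i_j,\qquad c^i_j\le c^{i+1}_{j+1}.
\]
It describes $k$ disjoint paths $c^1\le\dots\le c^k$, where path $i$ uses line $j$ during $(c^i_{j+1},c^i_j]$. Its length is
\[
|c|=\sum_{i=1}^k\sum_{j=1}^m\big(A(c^i_j,j)-A(c^i_{j+1},j)\big).
\]
Let $A^k[a,b;m]$ be the maximal length, and call a maximizing array an \textbf{optimizer}. We only consider environments in which optimizers exist. These include continuous environments, and step functions plus a common affine function.

\begin{lemma}\label{l:swap}
Let $k\le m\le r$ and $a'\le b'$. Let $c$ be a $k$-array from $a$ to $b$ across $r$ lines. Assume one of the following:
\begin{itemize}
\item[(i)] $c^i_{m+1}\le a'$ for all $i$, and $b'\le b$;
\item[(ii)] $c^i_{m+1}\ge a'$ for all $i$, and $b'\ge b$.
\end{itemize}
Then $|c|+A^k[a',b';m]\le A^k[a,b';r]+A^k[a',b;m]$.
\end{lemma}

\begin{proof}
Let $e$ be an optimizer for $A^k[a',b';m]$. Form $c\wedge e$ and $c\vee e$ coordinatewise on the indices $j\le m+1$. Both satisfy the inequalities defining an array. The total length is preserved, because length is a sum of functions of single coordinates.

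In case (i), $c\wedge e$ agrees with $c$ at $j=m+1$. Continued by $c$, it is an array from $a$ to $b'$ across $r$ lines, while $c\vee e$ is an array from $a'$ to $b$ across $m$ lines. In case (ii) the roles of $\wedge$ and $\vee$ are exchanged.
\end{proof}

Taking $m=r$ gives the quadrangle inequality
\begin{equation}\label{e:quad}
A^k[a,b';r]+A^k[a',b;r]\le A^k[a,b;r]+A^k[a',b';r],\qquad a\le a'\le b\le b'.
\end{equation}

\subsection{Recording tableaux}

Let $Q(w)$ be the Edelman--Greene recording tableau of a reduced word. Write $Q^*$ for the Sch\"utzenberger evacuation of $Q$, an involution on the standard tableaux of a given shape. We use four known facts.
\begin{itemize}
\item[(Q1)] The map $w\mapsto Q(w)$ is a bijection from a class of shape $\lambda$ onto the standard tableaux of shape $\lambda$. The tableau $Q(w_1\cdots w_j)$ is the restriction of $Q(w)$ to the entries $1,\dots,j$ \cite[Section 6]{EG}.
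\item[(Q2)] The recording tableau of $w_n\cdots w_1$ is the transpose of $Q(w)^*$ \cite[Section 7]{EG}.
\item[(Q3)] The longest strictly increasing and decreasing subsequences of $w$ have lengths $\lambda_1$ and $\lambda_1'$ \cite[Theorem 1.3]{TY}.
\item[(Q4)] For a permutation $\pi$, the recording tableau of $i\mapsto n+1-\pi_{n+1-i}$ is $Q(\pi)^*$ \cite[Chapter 7, Appendix 1]{Sta}.
\end{itemize}

From now on $w$ is uniform in a class of shape $\lambda$ with $r=\lambda_1'$ rows. By (Q1), $Q=Q(w)$ is a uniform standard tableau. Let $\omega_1<\dots<\omega_n$ be the order statistics of $n$ independent uniform variables on $[0,1]$, independent of $w$. Replacing each entry $i$ of $Q$ by $\omega_i$ gives the \textbf{Poissonized tableau}. It is uniform among the increasing fillings of $\lambda$ by numbers in $[0,1]$.

For $s\ge0$, let $\lambda_j(s)$ be the number of entries at most $s$ in row $j$. These functions form an environment $\Lambda(s,j)=\lambda_j(s)$. Put $L^k(a,b)=\Lambda^k[a,b;r]$ for $k\le r$. The next lemma is a version of the RSK isometry \cite{NY,DOV} for reduced words.

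\begin{lemma}\label{l:iso}
The first $k$ rows of the shape of $(w_i:a<\omega_i\le b)$ contain $L^k(a,b)$ boxes. In particular, $L^k(0,b)=\lambda_1(b)+\dots+\lambda_k(b)$.
\end{lemma}

\begin{proof}
A factor is obtained by taking a prefix, reversing, taking a prefix, and reversing again. By (Q1) and (Q2), its shape is determined by its endpoints and $Q$. So we may replace $w$ by any reduced word with the same recording tableau.

Read the rows of $Q$ from left to right, starting with row $r$ and ending with row $1$. Let $\pi_i$ be the position of $i$ in this reading word. The reading word has insertion tableau $Q$, so its inverse $\pi$ has recording tableau $Q$. For $i<i'$, we have $\pi_i<\pi_{i'}$ exactly when the row index of $i$ is at least that of $i'$. Hence the increasing subsequences of $\pi$ are the sets of entries that a single path across $\Lambda$ can collect. The claim is now Greene's theorem \cite{Gre} in its usual form with disjoint paths \cite{NY}.
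\end{proof}

\begin{lemma}\label{l:sym}
The following identities hold for finite-dimensional distributions, jointly in $k$:
\begin{align*}
L^k(a,b)&\overset d=L^k(s-b,s-a),&&0\le a\le b\le s,\\
L^k(a,b)&\overset d=L^k(s+a,s+b),&&0\le a\le b\le1-s.
\end{align*}
Here $s\in[0,1]$ is fixed.
\end{lemma}

\begin{proof}
Condition on the shape $\lambda(s)$. The entries in $[0,s]$ are order statistics of uniform variables, arranged according to an independent uniform standard tableau. Evacuating that tableau and reflecting the entries by $\omega\mapsto s-\omega$ preserves this law.

By (Q4), this operation reverses and complements the associated permutation. By Greene's theorem, reversing and complementing a factor does not change its shape. Since a fixed time is almost surely not an entry, the first identity follows. For the second, apply the first on $[0,1]$ and then on $[0,1-s]$.
\end{proof}

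\subsection{The scaling constants}

Put $N=\sqrt n$ and $\ell_i=\lambda_i-i$. Constants implicit in $\asymp$ depend only on $\eps$ and $t$. The product formula below is due to Kerov \cite{Ker}.

\begin{lemma}\label{l:const}
We have
\begin{equation}\label{e:gprod}
g(u)=(u+r)\prod_{i=1}^r\frac{u-1-\ell_i}{u-\ell_i}.
\end{equation}
If $(\lambda,t)$ is $\eps$-regular, then $tz\le\beta\le\lambda_1$ and
\[
r\asymp z\asymp g(z)\asymp N,\qquad |g''(z)|\asymp N^{-1},\qquad \sigma\asymp N^{1/3},\qquad\rho\asymp N^{-1/3}.
\]
\end{lemma}

\begin{proof}
The number of standard tableaux of shape $\lambda$ is $n!\prod_{i<j}(\ell_i-\ell_j)/\prod_i(\ell_i+r)!$. Removing the last box of row $j$ gives
\[
n\mu(\{\ell_j\})=(\ell_j+r)\prod_{i\ne j}\frac{\ell_j-1-\ell_i}{\ell_j-\ell_i}.
\]
So the two sides of \eqref{e:gprod} have the same residues. Both are $u+O(1/u)$ at infinity, and hence they are equal.

The equation for $z$ reads
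\begin{equation}\label{e:z}
n\int\frac{\mu(dx)}{(z-x)^2}=\frac t{1-t},
\end{equation}
and $\mu$ is supported in $(-r,\lambda_1)$. Thus $z\le\lambda_1+N/\sqrt t$. With \eqref{e:regular}, this gives $z-x\asymp N$ on the support, and $|g''(z)|\asymp N^{-1}$. Also $r\ge n/\lambda_1\ge\eps N$.

By \eqref{e:gprod}, $g(\lambda_1)=0$. Since $g$ is concave on $[\lambda_1,\infty)$, we get $z-\lambda_1\le g(z)/g'(z)=(1-t)g(z)$. The remaining claims follow from this and from $g(z)\le z$.
\end{proof}

\section{Convergence of the rows}\label{s:rows}

Let $\cA$ be the parabolic Airy line ensemble \cite{CH}. Throughout this section we assume the hypotheses of Theorem~\ref{t:main}.

\begin{proposition}\label{p:ALE}
The environments
\begin{equation}\label{e:An}
A_n(\tau,j)=\frac{\lambda_j(t+\rho\tau)-\beta}{\sigma}-2\sigma\tau
\end{equation}
converge in law to $\cA$.
\end{proposition}

We compute the correlation kernel, take its limit, and then prove tightness. Only the statement of the proposition is used later.

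\subsection{The correlation kernel}

For $p,q\in\mathbb Z$ and $h\in\R$, let $\phi_h(p,q)=h^{q-p}/(q-p)!$ if $q\ge p$, and $\phi_h(p,q)=0$ otherwise. These kernels satisfy $\phi_h\phi_{h'}=\phi_{h+h'}$. For $s\in(0,1)$ and an integer $q\ge-r$, put
\[
\Pi(u)=\prod_{i=1}^r(u-\ell_i),\qquad F_{s,q}(u)=\frac{(1-s)^{q-u}\,\Pi(u)}{\prod_{j=-r}^{q-1}(u-j)}.
\]
The poles of $1/F_{s,q}$ are the points $\ell_i\ge q$.

\begin{lemma}\label{l:kernel}
At any finite set of times in $(0,1)$, the particles $\lambda_i(s)-i$, $1\le i\le r$, form a determinantal process with kernel
\begin{equation}\label{e:K}
K(s',p;s,q)=-\mathbf 1_{s'<s}\,\phi_{s-s'}(p,q)+\frac1{(2\pi\ii)^2}\oint\!\!\oint\frac{F_{s,q}(u)}{F_{s',p}(v)}\,\frac{dv\,du}{(u-q)(u-v)} .
\end{equation}
The two contours are disjoint. The $u$-contour winds once around $[-r,\lambda_1\vee q]$. The $v$-contour winds once around each $\ell_i\ge p$, and zero times around the points of the $u$-contour. With the same contours for $p=q$,
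\begin{equation}\label{e:count}
\mathbb E\,\#\{i:\lambda_i(s)-i\ge q\}=\frac1{(2\pi\ii)^2}\oint\!\!\oint\frac{F_{s,q}(u)}{F_{s,q}(v)}\,\frac{dv\,du}{(u-v)^2}.
\end{equation}
\end{lemma}

\begin{proof}
By Aitken's formula \cite[Section 7.16]{Sta}, the increasing fillings of a skew shape $\kappa'/\kappa$ by numbers in an interval of length $h$ have volume $\det[\phi_h(\kappa_i-i,\kappa'_j-j)]$. So the joint law of the particles is a product of determinants. The Eynard--Mehta theorem \cite{Joh} gives the kernel
\begin{equation}\label{e:EM}
-\mathbf 1_{s'<s}\,\phi_{s-s'}(p,q)+\sum_{i=1}^r\phi_{1-s'}(p,\ell_i)\,\psi_i(s,q).
\end{equation}
Here $\psi_i$ is the unique linear combination of the functions $(s,q)\mapsto\phi_s(-l,q)$, $1\le l\le r$, with $\psi_i(1,\ell_j)=\mathbf 1_{i=j}$.

On the integers $j\ge-r$, the functions $\phi_1(-l,j)$ span the space of all $P(j)/(j+r)!$ with $P$ a polynomial of degree less than $r$. Lagrange interpolation therefore gives
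\[
\psi_i(1,j)=\frac{P_i(j)}{(j+r)!},\qquad P_i(u)=\frac{(\ell_i+r)!\;\Pi(u)}{\Pi'(\ell_i)\,(u-\ell_i)}.
\]
Applying $\phi_{s-1}$ and recognizing a sum of residues, we get
\[
\psi_i(s,q)=\sum_{j=-r}^q\frac{P_i(j)\,(s-1)^{q-j}}{(j+r)!\,(q-j)!}=\frac{(\ell_i+r)!}{\Pi'(\ell_i)}\,\frac1{2\pi\ii}\oint\frac{F_{s,q}(u)\,du}{(u-q)(u-\ell_i)}.
\]
The residue of $1/F_{s',p}$ at $\ell_i$ is $\phi_{1-s'}(p,\ell_i)(\ell_i+r)!/\Pi'(\ell_i)$. Evaluating the $v$-integral in \eqref{e:K} thus gives \eqref{e:EM}.

For \eqref{e:count}, let $R_q=F_{s,q}(u)/F_{s,q}(v)$. Then $R_q-R_{q+1}=R_q(u-v)/(u-q)$, so the sum of $K(s,j;s,j)$ over $q\le j<\lambda_1$ telescopes. The final term vanishes because $1/F_{s,\lambda_1}$ is entire.
\end{proof}

\subsection{Finite-dimensional distributions}

\begin{lemma}\label{l:fdd}
The finite-dimensional distributions of $A_n$ converge to those of $\cA$.
\end{lemma}

\begin{proof}
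Let $d=z-\beta=(1-t)g(z)$. We use the coordinates
\[
s=t+\rho\tau,\qquad q=\beta+2\sigma^2\tau+\sigma\xi,\qquad u=z+Ud/\sigma,
\]
and likewise $(\tau',\xi',V)$ for $(s',p,v)$. All estimates are uniform for bounded $\tau,\tau',\xi,\xi'$.

\medskip\noindent\textbf{Expansion at $z$.} By \eqref{e:gprod},
\[
\frac{F_{s,q}(u)}{F_{s,q}(u-1)}=\frac{u-q}{(1-s)g(u)}.
\]
The function $F_{s,q}$ has $O(N)$ zeros and poles, all real and at most $\lambda_1+O(N^{2/3})$. So $(\log F_{s,q})''=O(1/N)$ within distance $\eps N/2$ of $z$. For a small constant $\eta$ and $|u-z|\le\eta N$, it follows that
\begin{equation}\label{e:logder}
(\log F_{s,q})'(u)=\log\frac{u-q}{(1-s)g(u)}+O(1/N).
\end{equation}
In this disc $g^{(j)}=O(N^{1-j})$. Taylor's formula and \eqref{e:const} give
\begin{align*}
u-q-(1-s)g(u)&=\big[u-\beta-(1-t)g(u)\big]+\rho\tau\big[g(u)-g(z)\big]-\sigma\xi\\
&=\sigma(U^2+2\tau U-\xi)+O(1+|U|^3).
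\end{align*}
Also $(1-s)g(u)=d\,\big(1+O(N^{-1/3}(1+|U|))\big)$. Inserting these in \eqref{e:logder} and integrating, we find
\begin{equation}\label{e:local}
\frac{F_{s,q}(u)}{F_{s,q}(z)}=\exp\Big(\frac{U^3}3+\tau U^2-\xi U+O\big(N^{-1/3}(1+|U|^4)\big)\Big),\qquad|u-z|\le\eta N.
\end{equation}

\noindent\textbf{Choice of contours.} Let $\nu_n^+$ and $\nu_n^-$ put mass $1/N$ at each zero and each pole, respectively, of $u\mapsto F_{s,q}(Nu)$. They are supported in $[q/N,\lambda_1/N]$ and $[-r/N,q/N]$. It suffices to argue along subsequences, so assume that $\nu_n^\pm\to\nu^\pm$, $z/N\to\hat z$ and $\beta/N\to\hat\beta$. The limits do not depend on $\tau,\xi$.

The measures $\nu^\pm$ have densities at most one. By Lemma~\ref{l:const}, $\nu=\nu^+-\nu^-$ has total mass $-\hat\beta<0$. Set
\begin{equation}\label{e:Phi}
\Phi(u)=-u\log(1-t)+\int\log(u-x)\,\nu(dx),\qquad H=\operatorname{Re}\Phi-\Phi(\hat z).
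\end{equation}
By \eqref{e:logder}, $\Phi'$ is the limit near $\hat z$ of $\log\frac{Nu-\beta}{(1-t)g(Nu)}$. This function has a double zero at $z/N$, with second derivative $N^2|g''(z)|/g(z)\asymp1$. Hence $\Phi'(\hat z)=\Phi''(\hat z)=0<\Phi'''(\hat z)$.

Lemma~\ref{l:contour} now provides contours $\Gamma_-$ and $\Gamma_+$ through $\hat z$. We take $u\in z+N(\Gamma_--\hat z)$ and $v\in z+N(\Gamma_+-\hat z)$. To separate them, we cut off the corner of the $u$-contour at $z$ by a vertical segment on $\operatorname{Re}U=1$. The contours are then disjoint. The $v$-contour does not meet $(z,\infty)$, so it winds zero times around the points of the connected $u$-contour. The other requirements of Lemma~\ref{l:kernel} hold because of where the contours cross the real axis.

Outside the disc $|u-z|\le\eta N$, and outside the same disc for $v$, we claim that
\begin{equation}\label{e:far}
|F_{s,q}(u)/F_{s,q}(z)|\le e^{-cN},\qquad|F_{s',p}(z)/F_{s',p}(v)|\le e^{-cN}
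\end{equation}
for some $c>0$. On these parts of $\Gamma_-$ and $\Gamma_+$ we have $H\le-2c$ and $H\ge2c$, respectively. The logarithmic potentials of $\nu_n^\pm$ converge uniformly away from the intervals that support them. This leaves only the potential of $\nu_n^-$ near the left crossing point of $\Gamma_+$, where we need an upper bound. Replacing $\log|v-x|$ by $\log(|v-x|\vee\delta)$ gives an upper bound that converges uniformly, and changes the limit by $O(\delta)$. This proves \eqref{e:far}.

\medskip\noindent\textbf{The limit.} Multiply $K(s',p;s,q)$ by $F_{s',p}(z)/F_{s,q}(z)$, which does not change the point process, and by the density factor $\sigma$. Inside the disc, the contours follow rays at angles $\pm\pi/3$ and $\pm2\pi/3$. For small $\eta$, \eqref{e:local} bounds the two ratios of $F$'s there by $Ce^{-|U|^3/4}$ and $Ce^{-|V|^3/4}$. By \eqref{e:far} and dominated convergence, the double integral converges to
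\begin{equation}\label{e:airy}
\frac1{(2\pi\ii)^2}\iint\frac{e^{U^3/3+\tau U^2-\xi U}}{e^{V^3/3+\tau'V^2-\xi'V}}\,\frac{dV\,dU}{U-V}.
\end{equation}

For $\tau'<\tau$, put $\theta=(s-s')/(1-s')$. A direct computation gives
\[
\phi_{s-s'}(p,q)\,\frac{F_{s',p}(z)}{F_{s,q}(z)}=\binom{z-p}{q-p}\theta^{q-p}(1-\theta)^{z-q}.
\]
Here $\theta\to0$ and $(z-p)\theta=2\sigma^2(\tau-\tau')+O(1)$. By Stirling's formula, $\sigma$ times this expression converges to
\begin{equation}\label{e:heat}
\frac1{\sqrt{4\pi(\tau-\tau')}}\exp\Big(-\frac{(\xi-\xi')^2}{4(\tau-\tau')}\Big).
\end{equation}

Subtracting \eqref{e:heat} from \eqref{e:airy} when $\tau'<\tau$ gives the extended Airy kernel in parabolic coordinates, which is a correlation kernel for $\cA$. The convergence is locally uniform, so the rescaled point processes converge vaguely.

The same estimates apply to \eqref{e:count}. Since $\operatorname{Re}(U-V)\ge1$ on the limiting contours, the expected number of particles above level $\xi\ge0$ tends to a limit that is at most $Ce^{-\xi}$. So no particle escapes to $+\infty$. The top particles therefore converge jointly at any finite set of times.
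\end{proof}

\subsection{Tightness}

As in \cite{DNV}, a one-sided comparison with a bridge is enough once the finite-dimensional distributions converge. We apply it to the sums $Y(s)=\lambda_1(s)+\dots+\lambda_k(s)$.

\begin{lemma}\label{l:chord}
Let $0\le a<b\le1$ and $h>0$. Given $(\lambda(s):s\notin(a,b))$, the probability that $Y$ falls at least $h$ below its chord on $[a,b]$ is at most $2e^{-2h^2/J}$, where $J=Y(b)-Y(a)$.
\end{lemma}

\begin{proof}
Condition also on the entries in rows $k+1,\dots,r$. Consider the $J$ boxes of $\lambda(b)/\lambda(a)$ in the first $k$ rows, and let $O$ be the polytope of their weakly increasing fillings by numbers in $[a,b]$. Their entries are uniform on $O\cap D$, where $D$ is the decreasing set of upper bounds imposed by the lower rows. The event in question is increasing in these entries.

The set $O$ is closed under coordinatewise minimum and maximum, so its uniform measure satisfies the FKG inequality \cite{KR}. Removing the conditioning on $D$ can therefore only increase the probability. Under the uniform measure on $O$, the set of entries has the law of $J$ independent uniform points. The Dvoretzky--Kiefer--Wolfowitz inequality, with Massart's constant, gives the bound.
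\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:ALE}]
By Lemma~\ref{l:fdd}, it suffices to control the oscillation of $B=A_n(\cdot,1)+\dots+A_n(\cdot,k)$ on $[-R,R]$ for fixed $k,R$. Fix $h,\delta\in(0,1/2)$. Consider an interval of length at most $2\delta$ over which the increment of $B$ is at most $1$. For large $n$ it has $J\le5k\sigma^2\delta$. By Lemma~\ref{l:chord}, the conditional probability that $B$ falls $h$ below its chord there is at most
\[
p_\delta=2\exp\big(-2h^2/(5k\delta)\big).
\]

Let $G$ be the event that all increments of $B$ between consecutive points of $\delta\mathbb Z\cap[-R-1,R+1]$ are at most $h$ in absolute value. Fix a mesh interval $[\tau_0,\tau_0+\delta]$ that meets $[-R,R]$. The probability that $G$ holds and $B<B(\tau_0)-2h$ somewhere in this interval is at most $p_\delta$.

For the upper bound, take a finite subset of the interval, and let $\tau^*$ be its first point with $B>B(\tau_0)+8h$. The event
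\[
\{\tau^*=\tau,\ |B(\tau_0+2\delta)-B(\tau_0)|\le2h\}
\]
is determined by the rows outside $(\tau,\tau_0+2\delta)$. On this event, the chord over $[\tau,\tau_0+2\delta]$ is at least $B(\tau_0)+3h$ at time $\tau_0+\delta$. On $G$, however, $B(\tau_0+\delta)\le B(\tau_0)+h$. Summing over $\tau$, the probability that $G$ holds and $\tau^*$ exists is at most $p_\delta$. By right continuity, we may let the finite set increase to a dense set.

Thus, outside an event of probability $\mathbb P(G^c)+O(p_\delta/\delta)$, the oscillation of $B$ on every mesh interval is at most $16h$. By Lemma~\ref{l:fdd} and the continuity of $\cA$, this probability tends to zero as $n\to\infty$ and then $\delta\to0$.
\end{proof}

\section{Actions with several paths}\label{s:actions}

In this section we state the convergence criterion, deduce Theorem~\ref{t:main} from it, and then prove the criterion.

Write $\Sigma_k=\cA(\cdot,1)+\dots+\cA(\cdot,k)$ and $a_m(x)=-\sqrt{m/(2x)}$. We use the following known results.
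\begin{itemize}
\item[(P1)] There is a coupling of $\cA$ and $\cS$ in which, almost surely, for all rational $x>0$ and $y,y'$,
\[
\cS(x,y')-\cS(x,y)=\lim_{m\to\infty}\big(\cA^1[a_m(x),y';m]-\cA^1[a_m(x),y;m]\big).
\]
Moreover, $\cS(x,\cdot)\overset d=\Sigma_1(\cdot-x)$, and $\Sigma_1(y)=-y^2+o(|y|)$ almost surely as $|y|\to\infty$ \cite{DOV}.
\item[(P2)] The process $\Sigma_k(y)+ky^2$ is stationary, integrable and ergodic \cite{CS}.
\item[(P3)] The family $(\cS^k)_{k\ge1}$ is the joint scaling limit of the $k$-path values in Brownian last passage percolation. Its law is invariant under $(x,y)\mapsto(x+R,y+R)$ \cite{DZ}.
\end{itemize}

\begin{theorem}\label{t:crit}
Let $A_n$ be random environments on $[-\alpha_n,\infty)$ with $r_n$ lines, where $\alpha_n,r_n\to\infty$. For constants $\kappa_n$ and $x\ge0$, put
\[
T_n^k(x,y)=A_n^k[x-\alpha_n,y;r_n]+k\kappa_n .
\]
Assume the following convergences in law.
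\begin{itemize}
\item[(A1)] $A_n\to\cA$.
\item[(A2)] For each $k$, we have $T_n^k(x,\cdot)\to\Sigma_k(\cdot-x)$ for each $x\ge0$, and $T_n^k(\cdot,y)\to\Sigma_k(y-\cdot)$ for each $y$.
\end{itemize}
Then $(T_n^k)_{k\ge1}$ converges in law to $(\cS^k)_{k\ge1}$ on $[0,\infty)\times\R$.
\end{theorem}

For $k=1$, the function $T_n^1(x,\cdot)$ is the top line of an action in the sense of \cite{VW}, and the statement follows from their convergence criterion. The proof below treats all $k$ at once.

\subsection{Proof of Theorem~\ref{t:main}}

Take $A_n$ from \eqref{e:An}, with $r_n=r$, $\alpha_n=t/\rho$ and $\kappa_n=2\sigma\alpha_n-\beta/\sigma$. Then
\[
T_n^k(x,y)=\frac{L^k(\rho x,\,t+\rho y)-k\beta}\sigma-2k\sigma(y-x).
\]
Assumption (A1) is Proposition~\ref{p:ALE}. By Lemmas~\ref{l:iso} and~\ref{l:sym}, if either $x$ or $y$ is fixed, then $T_n^k(x,y)$ has the same finite-dimensional distributions in the other variable as $\sum_{j\le k}A_n(y-x,j)$. This holds on any compact set for large $n$. These processes are continuous from one side, so their oscillations are determined by countably many values. Hence (A2) also follows from Proposition~\ref{p:ALE}, and Theorem~\ref{t:crit} applies.

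Now let
\[
\hat T_n^k(x,y)=\frac{L^k(t_0+\rho x,\,t_0+t+\rho y)-k\beta}\sigma-2k\sigma(y-x).
\]
Fix $R>0$. By Lemma~\ref{l:sym}, the family $\hat T_n^k(\cdot-R,\cdot-R)$ has the same law as the family $T_n^k$ on any compact subset of $[0,\infty)\times\R$, for large $n$. With (P3), this shows that $(\hat T_n^k)_k\to(\cS^k)_k$ on $\R^2$.

It remains to remove the Poissonization. By Lemma~\ref{l:iso},
\[
I^k(a,b)=L^k(\omega_{\lfloor an\rfloor},\omega_{\lfloor bn\rfloor}),\qquad \omega_0=0.
\]
We have $\sup_a|\omega_{\lfloor an\rfloor}-a|=O(1/N)$ in probability. So the left side of \eqref{e:main} equals $\hat T_n^k(x',y')+O(\sigma N^{-2/3})$, where $|x'-x|$ and $|y'-y|$ are $O(N^{-2/3})$, uniformly and in probability. Since $\sigma N^{-2/3}\to0$ and the limit is continuous, the theorem follows. \qed

\subsection{Proof of Theorem~\ref{t:crit}}

By \eqref{e:quad}, for $x\in[0,R]$ the increments of $T_n^k(x,\cdot)$ lie between those of $T_n^k(0,\cdot)$ and $T_n^k(R,\cdot)$. Likewise, for $|y|\le R$ the increments of $T_n^k(\cdot,y)$ lie between those of $T_n^k(\cdot,\pm R)$. By (A2), each $T_n^k$ is tight, with continuous limits.

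Pass to a subsequence and a coupling in which, almost surely, $A_n\to\cA$ and $T_n^k\to T^k$ uniformly on compact sets, for all $k$. Couple $\cS$ to $\cA$ as in (P1), and set $T_n^0=T^0=0$. By (A2) and (P1), almost surely, for all rational $x,x'>0$,
\begin{equation}\label{e:growth}
T^1(x,y')-\cS(x',y')=2(x-x')y'+o(|y'|)\qquad\text{as }|y'|\to\infty.
\end{equation}
Fix a realization with these properties. The first lemma locates all $k$ paths of an optimizer.

\begin{lemma}\label{l:locate}
Let $x,x'>0$ and $y$ be rational, with $x\ne x'$, and let $k\ge1$. For all large $m$, and then all large $n$, every optimizer $c$ for $T_n^k(x,y)$ satisfies
\[
\max_i c^i_{m+1}\le a_m(x')\quad\text{if }x<x',\qquad \min_ic^i_{m+1}\ge a_m(x')\quad\text{if }x>x'.
\]
\end{lemma}

\begin{proof}
Let $x<x'$. Suppose that for infinitely many $m$ there are infinitely many $n$ with an optimizer satisfying $c^k_{m+1}>a_m(x')$. Take a rational $y'>y$, and apply Lemma~\ref{l:swap}(ii) to the single path $c^k$. The other paths form a $(k-1)$-array, so
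\[
T_n^k(x,y)+A_n^1[a_m(x'),y';m]\le T_n^{k-1}(x,y)+T_n^1(x,y')+A_n^1[a_m(x'),y;m].
\]
Let $n\to\infty$ and then $m\to\infty$. By (P1),
\begin{equation}\label{e:contra}
T^k(x,y)-T^{k-1}(x,y)-\cS(x',y)\le T^1(x,y')-\cS(x',y').
\end{equation}
The left side is finite and does not depend on $y'$. By \eqref{e:growth}, the right side tends to $-\infty$ as $y'\to\infty$. This is a contradiction.

For $x>x'$, suppose instead that $c^1_{m+1}<a_m(x')$ along such sequences. Lemma~\ref{l:swap}(i), applied to $c^1$, gives \eqref{e:contra} for every rational $y'<y$. Letting $y'\to-\infty$ gives a contradiction again.
\end{proof}

\begin{lemma}\label{l:buse}
For all rational $x'>0$ and $y<y'$, and all $k\ge1$,
\begin{equation}\label{e:buse}
T^k(x',y')-T^k(x',y)=\lim_{m\to\infty}\big(\cA^k[a_m(x'),y';m]-\cA^k[a_m(x'),y;m]\big).
\end{equation}
\end{lemma}

\begin{proof}
Denote the difference inside the limit by $b_m$. For rational $0<x<x'$, Lemma~\ref{l:locate} allows us to apply Lemma~\ref{l:swap}(i) to an optimizer for $T_n^k(x,y')$, with $a'=a_m(x')$ and $b'=y$. Letting $n\to\infty$ and then $m\to\infty$ gives
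\[
T^k(x,y')-T^k(x,y)\le\liminf_m b_m .
\]
For rational $x>x'$, apply Lemma~\ref{l:swap}(ii) to an optimizer for $T_n^k(x,y)$, with $b'=y'$. This gives
\[
T^k(x,y')-T^k(x,y)\ge\limsup_m b_m .
\]
Let $x\to x'$ from both sides and use the continuity of $T^k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:crit}]
Fix a rational $x>0$. By \eqref{e:buse}, the increments of $T^k(x,\cdot)$ are an explicit function of $\cA$. By (A2) and (P2), almost surely,
\[
\lim_{R\to\infty}\frac1R\int_0^R\big(T^k(x,y)+k(y-x)^2\big)\,dy=\mathbb E\,\Sigma_k(0).
\]
This fixes the additive constant, as in \cite{DOV,VW}. By continuity, $(T^k)_{k\ge1}$ is a measurable function of $\cA$. That function depends neither on the subsequence nor on the model. So every sequence satisfying (A1) and (A2) converges, and all such sequences have the same limit.

To identify the limit, let $A_n$ be the rescaled Brownian melon. It satisfies (A1) by \cite{CH}. By the RSK isometry \cite[Proposition 4.1]{DOV}, the $T_n^k$ are the rescaled $k$-path values across independent Brownian motions, and $T_n^k(0,\cdot)$ is the sum of the top $k$ lines. Assumption (A2) follows because the Brownian environment is invariant under translation and rotation by $180$ degrees. By (P3), the limit is $(\cS^k)_{k\ge1}$.
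\end{proof}

\section{Applications}\label{s:appl}

It remains to check \eqref{e:regular} in each example and to compute the constants.

\subsection{Balanced classes}

\begin{proof}[Proof of Corollary~\ref{c:short}]
Given its class, $w$ is uniform. By (Q3), we may restrict to classes with $\lambda_1\vee\lambda_1'\le C\sqrt n$. For these, \eqref{e:z} gives $t/(1-t)\ge n/(z+C\sqrt n)^2$. Hence
\[
z-\lambda_1\ge\Big(\sqrt{\tfrac{1-t}{t}}-2C\Big)\sqrt n .
\]
The constant is positive when $t<1/(1+4C^2)$, so all these classes are $\eps$-regular for one $\eps>0$. Theorem~\ref{t:main} holds along every sequence of such classes. The convergence is therefore uniform over them, and it passes to mixtures.
\end{proof}

For example, let $\pi$ be any permutation of $M$ elements with $n\ge cM^2$ inversions. The moves \eqref{e:moves} preserve the set of reduced words of $\pi$. These words use fewer than $M\le\sqrt{n/c}$ different letters. So \eqref{e:main} holds for a uniform reduced word of $\pi$ whenever $t<c/(c+4)$.

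The corollary also applies to a uniform permutation conditioned on any nonempty set of shapes that fit in a square of side $C\sqrt n$, however small the probability of that set.

\subsection{Random sorting networks}

\begin{proof}[Proof of Corollary~\ref{c:sort}]
Sorting networks are the reduced words of the reverse permutation. They form a single class, of shape $(M-1,M-2,\dots,1)$ \cite{EG}. Here $r=M-1$ and $\ell_i=M-2i$, so \eqref{e:gprod} gives
\[
g(u)^2=(u^2-M^2)\prod_{i=1}^M\Big(1-\frac1{(u-M-1+2i)^2}\Big)^{-1}.
\]
Therefore $g(Mu)/M=\sqrt{u^2-1}+O(1/M)$, locally uniformly on $\operatorname{Re}u>1$. By Cauchy's formula the same estimate holds for derivatives. It follows that
\[
z=\frac M{\sqrt{t(2-t)}}+O(1),\qquad g(z)=\frac{(1-t)M}{\sqrt{t(2-t)}}+O(1),\qquad g''(z)=-\frac{M^2}{g(z)^3}\big(1+O(1/M)\big).
\]
Since $t(2-t)<1$, the pair $(\lambda,t)$ is $\eps$-regular for some $\eps>0$ and all large $M$. The constants \eqref{e:const} agree with those in the corollary, up to an additive $O(1)$ in $\beta$ and factors $1+O(1/M)$ in $\sigma$ and $\rho$. These errors do not affect the limit in \eqref{e:main}.
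\end{proof}

\subsection{Extremal Erd\H os--Szekeres permutations}\label{s:ES}

Let $w$ be uniform among the permutations of $M^2$ elements with no monotone subsequence longer than $M$. Its shape is the $M\times M$ square. Thus $\mu=\delta_0$, $g(u)=u-M^2/u$ and $z=M\sqrt{(1-t)/t}$. Theorem~\ref{t:main} applies for every $t<1/2$, with
\[
\beta=2M\sqrt{t(1-t)},\qquad\sigma^3=M(1-2t)^2\sqrt{t(1-t)},\qquad\rho=\frac{2\sigma^2\sqrt{t(1-t)}}{(1-2t)M}.
\]
The value of $\beta$ agrees with the law of large numbers in \cite{PR}.

For $t>1/2$, comparison with factors of length just below $1/2$ gives $I^1(t_0,t_0+t)/M\to1$. But $\beta/M=2\sqrt{t(1-t)}<1$, so \eqref{e:main} fails. This shows that the second condition in \eqref{e:regular} is needed.

\appendix
\section{Steepest descent contours}

Let $\Phi$ and $H$ be as in \eqref{e:Phi}. Recall that $\nu=\nu^+-\nu^-$ has bounded density, negative total mass, and compact support in $(-\infty,\hat z)$. The measure $\nu^-$ lies to the left of $\hat\beta$ and $\nu^+$ lies to the right, where $\hat\beta<\hat z$. Also $\Phi'(\hat z)=\Phi''(\hat z)=0<\Phi'''(\hat z)$. The function $H$ is continuous on $\mathbb C$, symmetric under conjugation, and harmonic in the open upper half-plane $\mathbb H$.

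\begin{lemma}\label{l:contour}
There are piecewise smooth closed contours $\Gamma_-$ and $\Gamma_+$, each formed by a path through $\mathbb H$ from $\hat z$ to a real point together with its mirror image, with the following properties.
\begin{itemize}
\item $\Gamma_-$ leaves $\hat z$ along a segment at angle $\pi/3$. Its other real point can be taken arbitrarily far to the left. We have $H<0$ on $\Gamma_-\setminus\{\hat z\}$.
\item $\Gamma_+$ leaves $\hat z$ along a segment at angle $2\pi/3$. Its other real point is less than $\hat\beta$. We have $H>0$ on $\Gamma_+\setminus\{\hat z\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $y>0$. The function $f(x)=(\hat z-x)^2\log\big(1+y^2/(\hat z-x)^2\big)$ is strictly decreasing on $x<\hat z$. Since $\int(\hat z-x)^{-2}\nu(dx)=-\Phi''(\hat z)=0$, we have
\[
H(\hat z+\ii y)=\frac12\int\frac{f(x)-f(\hat\beta)}{(\hat z-x)^2}\,\nu(dx)<0.
\]
Because the total mass of $\nu$ is negative, $H(u)\to-\infty$ as $|u|\to\infty$ with $\operatorname{Re}u\le\hat z$.

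For small $\eta$,
\[
H(\hat z+\eta e^{\ii\theta})=\tfrac16\Phi'''(\hat z)\eta^3\cos3\theta+O(\eta^4),
\]
and this expansion may be differentiated in $\theta$. The function is negative for $\theta\in[\pi/3,5\pi/12]$. It is increasing on $[5\pi/12,\pi/2]$ and negative at $\pi/2$, so it is negative there too. To form $\Gamma_-$, follow the segment to $\hat z+\eta e^{\ii\pi/3}$, the arc to $\hat z+\ii\eta$, the vertical segment to $\hat z+\ii R$, and the quarter circle to $\hat z-R$, with $R$ large.

Let $D$ be the component of $\{u\in\mathbb H:H(u)>0\}$ that contains a short segment from $\hat z$ at angle $2\pi/3$. By the first paragraph, $D$ lies to the left of $\hat z$ and is bounded. We have $H=0$ on $\partial D\cap\mathbb H$. So the positive maximum of $H$ on $\overline D$ is attained at a real point $x_0$. By continuity, $D$ contains a small upper half-disc around $x_0$. By symmetry, $x_0$ is a local maximum of $H$ in $\mathbb C$.

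If $x_0>\hat\beta$, then $H$ is subharmonic near $x_0$, and hence constant there. This is impossible, since $H$ is harmonic and nonconstant in $\mathbb H$. Thus $x_0\le\hat\beta$. Continue the short segment by a polygonal path in $D$ to a real point slightly to the left of $x_0$. Together with its mirror image, this path is $\Gamma_+$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ACH} A. Aggarwal, I. Corwin and M. Hegde, Scaling limit of the colored ASEP and stochastic six-vertex models, arXiv:2403.01341.
\bibitem{AHRV} O. Angel, A. Holroyd, D. Romik and B. Vir\'ag, Random sorting networks, \emph{Adv. Math.} 215 (2007).
\bibitem{BBFM} J. Borga, C. Boutillier, V. F\'eray and P.-L. M\'eliot, A determinantal point process approach to scaling and local limits of random Young tableaux, arXiv:2307.11885.
\bibitem{CH} I. Corwin and A. Hammond, Brownian Gibbs property for Airy line ensembles, \emph{Invent. Math.} 195 (2014).
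\bibitem{CS} I. Corwin and X. Sun, Ergodicity of the Airy line ensemble, \emph{Electron. Commun. Probab.} 19 (2014).
\bibitem{DNV} D. Dauvergne, M. Nica and B. Vir\'ag, Uniform convergence to the Airy line ensemble, arXiv:1907.10160.
\bibitem{DOV} D. Dauvergne, J. Ortmann and B. Vir\'ag, The directed landscape, \emph{Acta Math.} 229 (2022).
\bibitem{DS} D. Dauvergne and F. Syed, Down-the-middle isometries for the Airy and KPZ sheets, arXiv:2609.26902.
\bibitem{DV} D. Dauvergne and B. Vir\'ag, The scaling limit of the longest increasing subsequence, arXiv:2104.08210.
\bibitem{DZ} D. Dauvergne and L. Zhang, Disjoint optimizers and the directed landscape, arXiv:2102.00954.
\bibitem{DM} E. Duse and A. Metcalfe, Universal edge fluctuations of discrete interlaced particle systems, \emph{Ann. Math. Blaise Pascal} 25 (2018).
\bibitem{EG} P. Edelman and C. Greene, Balanced tableaux, \emph{Adv. Math.} 63 (1987).
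\bibitem{GR} V. Gorin and M. Rahman, Random sorting networks: local statistics via random matrix laws, \emph{Probab. Theory Related Fields} 175 (2019).
\bibitem{Gre} C. Greene, An extension of Schensted's theorem, \emph{Adv. Math.} 14 (1974).
\bibitem{Joh} K. Johansson, Discrete polynuclear growth and determinantal processes, \emph{Comm. Math. Phys.} 242 (2003).
\bibitem{KR} S. Karlin and Y. Rinott, Classes of orderings of measures and related correlation inequalities I, \emph{J. Multivariate Anal.} 10 (1980).
\bibitem{Ker} S. Kerov, Anisotropic Young diagrams and Jack symmetric functions, \emph{Funct. Anal. Appl.} 34 (2000).
\bibitem{Mar} P. Marchal, Rectangular Young tableaux and the Jacobi ensemble, arXiv:1510.06598.
\bibitem{NY} M. Noumi and Y. Yamada, Tropical Robinson--Schensted--Knuth correspondence and birational Weyl group actions, \emph{Adv. Stud. Pure Math.} 40 (2004).
\bibitem{Pet} L. Petrov, Asymptotics of random lozenge tilings via Gelfand--Tsetlin schemes, \emph{Probab. Theory Related Fields} 160 (2014).
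\bibitem{PR} B. Pittel and D. Romik, Limit shapes for random square Young tableaux and plane partitions, arXiv:math/0405190.
\bibitem{Sta} R. Stanley, \emph{Enumerative Combinatorics}, Vol. 2, Cambridge University Press, 1999.
\bibitem{TY} H. Thomas and A. Yong, Longest increasing subsequences, Plancherel-type measure and the Hecke insertion algorithm, arXiv:0801.1319.
\bibitem{VW} B. Vir\'ag and X. Wu, Actions in the Airy line ensemble and convergence to the Airy sheet, arXiv preprint, November 2025.
\end{thebibliography}

\end{document}
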